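# Infinitely many periodic billiard trajectories in a generic smooth domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $C^\infty$-generic bounded smooth domain in $\mathbb R^d$, $d\ge2$, has infinitely many periodic billiard trajectories. In fact, the reciprocals of their numbers of reflections have a divergent sum. No convexity and no condition on the topology is assumed. The proof uses an elementary Morse theory on the space of loops that leave the domain.

## 1. Introduction

A *table* is a bounded domain $\Omega\subset\mathbb R^d$, $d\ge 2$, with $C^\infty$ boundary $M$ and outer unit normal $\nu$. An *orbit* is an oriented closed polygon $P\subset\overline\Omega$ with vertices $p_i\in M$, $i\in\mathbb Z/n$, such that

$$u_i-u_{i+1}=\lambda_i\,\nu(p_i),\qquad \lambda_i>0,\qquad\text{where } u_i=\frac{p_i-p_{i-1}}{|p_i-p_{i-1}|}. \tag{1}$$

Orbits are taken up to cyclic relabelling. We write $n(P)$ for the number of reflections, $\ell(P)$ for the length and $P^k$ for the $k$-th iterate. A *periodic trajectory* is a non-iterated orbit, taken up to reversal.

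### Known results

Strictly convex tables have infinitely many periodic trajectories. This is due to Birkhoff [Bi] for $d=2$. In higher dimensions there are lower bounds by Farber–Tabachnikov [FT], Karasev [K] and Mazzucchelli [M]. These come from counting critical points of the perimeter

$$L(x_1,\dots,x_n)=\sum_{i\in\mathbb Z/n}|x_i-x_{i+1}|\qquad\text{on } M^n .$$

Duzhin [D1, D2] extended the count to arbitrary closed submanifolds $M$, in terms of Betti numbers. When $M$ bounds a non-convex table, however, the polygons he counts may pass through the wall. His bounds therefore do not produce trajectories of the actual billiard.

For an arbitrary table, Benci and Giannoni [BG] proved that there is at least one periodic trajectory. Albers–Mazzucchelli [AM] and Irie [I] added bounds on its length. Recently Witt [W] obtained infinitely many, with quadratic growth, for planar disc-like tables that have two intersecting two-bounce orbits satisfying an inequality between their rotation numbers. To my knowledge, no result gave infinitely many periodic trajectories for a generic table, even in the plane.

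### Results

Fix a table with boundary $M$. Let $\mathcal E$ be the space of embeddings $M\to\mathbb R^d$ isotopic to the inclusion, with the $C^\infty$ topology. It is a second countable Baire space, and each $f\in\mathcal E$ bounds a table $\Omega_f$.

**Theorem A.** *For every $f$ in a residual subset of $\mathcal E$, the table $\Omega_f$ has infinitely many periodic trajectories $\gamma$, and*

$$\sum_\gamma \frac1{n(\gamma)}=\infty .$$

In particular, for each $\varepsilon>0$ there are infinitely many $N$ for which at least $N/(\log N)^{1+\varepsilon}$ periodic trajectories have at most $N$ reflections.

The genericity condition is explicit. An orbit is *ordinary* if its open edges lie in $\Omega$. It is *nondegenerate* if it is a nondegenerate critical point of $L$ on $M^n$. A table is *bumpy* if all its orbits, iterates included, are ordinary and nondegenerate. Let $\operatorname{ind}P$ be the Morse index of $L$ at $P$, and define

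$$\deg P=n(P)+\operatorname{ind}P,\qquad \mu(P)=\lim_{k\to\infty}\frac{\deg P^k}{k},\qquad \sigma(P)=\frac{\mu(P)}{\ell(P)} .$$

We call $\sigma$ the *slope*. It is unchanged by iteration and reversal. A *neck* is a periodic trajectory $\gamma$ with two reflections and $\operatorname{ind}\gamma^k=0$ for all $k$.

**Theorem B.** *Let $\Omega$ be a bumpy table.*

1. *$\Omega$ has a periodic trajectory that is not a neck.*
2. *Suppose that $\gamma$ is not a neck and that no other periodic trajectory has the same slope. Then for every $\varepsilon>0$,*
$$\sum_{|\sigma(\gamma')-\sigma(\gamma)|<\varepsilon}\frac1{n(\gamma')}=\infty .$$
3. *If all periodic trajectories of $\Omega$ are hyperbolic, there are infinitely many.*

Thus every bumpy table has at least two periodic trajectories. Whether *every* table has infinitely many is not settled here.

Theorem A is the billiard counterpart of the generic existence theorems for closed geodesics [R] and for closed characteristics [V, GG]. It does not follow from them by smoothing the wall. Only the table may be perturbed, and distinct orbits of the smoothed flows need not converge to distinct billiard trajectories.

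The main step is a Morse theory (Theorem C) in which each actual orbit has an explicit contribution. Polygons that cross the wall and rays that glide along it contribute nothing.

Several ideas are borrowed. The use of loops that meet the boundary comes from Irie [I], who showed that nonzero relative homology yields an orbit. Comparing lengths with mean indices goes back to Ekeland–Hofer [EH] and Ginzburg–Gürel [GG]. The use of bars of bounded length follows Çineli–Ginzburg–Gürel [CGG].

## 2. Indices of iterates

We recall Bott's iteration formula [Bo]. The billiard version is in [M, §3], and its proof uses only that reflections are transversal.

Let $P$ be an ordinary orbit with $n$ reflections and linearized Poincaré map $\Pi$. For $|z|=1$, the Hessian of $L$ defines a Hermitian form $H_z$ on the sequences $v_j\in T_{p_j}M\otimes\mathbb C$ with $v_{j+n}=zv_j$. Let $\Lambda(z)=\Lambda(\bar z)$ be its index. Then $\ker H_z\cong\ker(\Pi-z)$, and

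$$\operatorname{ind}P^k=\sum_{z^k=1}\Lambda(z).$$

The summand $\Lambda(z)$ is the multiplicity of the eigenvalue $z$ of the shift by $n$, acting on the negative space of the Hessian at $P^k$. The orbit is *hyperbolic* if every $H_z$ is nondegenerate.

On the subspace $\{v_0=0\}$, which has codimension $d-1$, the form $H_z$ does not depend on $z$. Hence $\Lambda$ varies by at most $d-1$. So for every ordinary orbit $P$, iterated or not,

$$\mu(P)=n+\int_0^1\Lambda(e^{2\pi i\theta})\,d\theta,\qquad |\deg P-\sigma(P)\ell(P)|\le d-1. \tag{2}$$

We note three consequences.

- Since $\Lambda$ is lower semicontinuous, $\mu(\gamma)\ge2$, with equality exactly for necks.
- If $\gamma$ is hyperbolic, then $\mu(\gamma)$ is an integer and $\deg\gamma^k=k\mu(\gamma)$.
- Since $H_z$ is degenerate for only finitely many $z$, the number $\mu$ varies continuously with the table and the orbit.

For a non-iterated orbit $\gamma$ with $n$ reflections,

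$$\deg\gamma^k-\deg\gamma\equiv (k-1)\bigl(n+\Lambda(-1)\bigr)\pmod 2. \tag{3}$$

Call $\gamma^k$ *good* if this number is even. Odd iterates are good.

**Lemma 1.** *A bumpy table has finitely many orbits with a given number of reflections.*

*Proof.* Otherwise take distinct orbits $P_q$ for which the vertices, the vectors $u_i$ and the numbers $\lambda_i$ converge. By (1), $\sum\lambda_i\nu(p_i)=0$, so the vertices cannot all tend to one point.

In the limit, merge consecutive equal vertices and add their equations (1). Then delete the vertices whose total $\lambda$ is zero. The result is an orbit $P$, which is ordinary by assumption. Hence $P_q$ follows $P$ and makes exactly one reflection near each of its vertices. So $P$ is a non-isolated critical point of $L$, contradicting nondegeneracy. ∎

## 3. Loops that leave the table

Let $\rho$ be the signed distance to $M$, positive outside $\Omega$. Fix a bounded open convex set $B\supset\overline\Omega$. Choose $r>0$ so that $\{|\rho|<3r\}$ is a tubular neighbourhood of $M$ contained in $B$.

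Let $\mathcal L$ be the space of absolutely continuous loops $\alpha:\mathbb R/\mathbb Z\to B$, with the $W^{1,1}$ topology. It is convex, and the length $\ell$ is a continuous convex function on it. Put

$$\operatorname{depth}\alpha=\max\rho\circ\alpha,\qquad T=\{\alpha\in\mathcal L:\operatorname{depth}\alpha>0\},\qquad T^t=T\cap\{\ell<t\}.$$

Homology has coefficients in $\mathbb F=\mathbb Q$ or $\mathbb F_2$.

**Lemma 2.** *(a) Let $R=2\operatorname{diam}B$. The inclusion $T^t\to T^{t+R}$ is null-homotopic for every $t>0$.*

*(b) $H_{d-1}(T^t)\neq0$ for $0<t<r$.*

*Proof.* (a) Fix $o\in B\setminus\overline\Omega$. Attach to $\alpha$ a segment, traversed back and forth, that grows from $\alpha(0)$ until it reaches $o$. Then contract the resulting loop to $o$ by homotheties.

(b) Fix $x\in\Omega$ with $\rho(x)=-r$. Evaluation $\alpha\mapsto\alpha(0)$ maps $T^t$ into $\mathbb R^d\setminus\{x\}$. The constant loops on the hypersurface $\{\rho=r\}$ form a cycle whose image links $x$ once. ∎

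To an orbit $P$ we assign two formal *generators* $P^-$ and $P^+$. They have *level* $\ell(P)$ and *degrees* $\deg P-1$ and $\deg P$, respectively. If $\mathbb F=\mathbb F_2$ we do this for every orbit. If $\mathbb F=\mathbb Q$ we do it only for good orbits.

**Theorem C.** *Let $\Omega$ be bumpy, $c>0$ and $j\ge0$. For all $a<c<b$ sufficiently close to $c$, the dimension of $H_j(T^b,T^a)$ equals the number of generators of level $c$ and degree $j$.*

In this section we localize the homology near the orbits. In the next we compute the contribution of each orbit.

### Neighbourhoods of orbits

Parametrize an orbit of length $c$ by arc length, as a $c$-periodic map $P:\mathbb R\to\mathbb R^d$. A *phase* is an increasing homeomorphism $\varphi$ of $\mathbb R$ with $\varphi(t+1)=\varphi(t)+c$. Define the open set

$$U_\delta(P)=\{\alpha\in\mathcal L:\ \sup|\alpha-P\circ\varphi|<\delta\ \text{ for some phase }\varphi\}.$$

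Fix $c>0$ and an integer $K$. Let $\mathcal P$ be the set of orbits of length $c$ with at most $K$ reflections, and put $U_\delta=\bigcup_{P\in\mathcal P}U_\delta(P)$.

For $\rho(x)\ge0$, let $D(x)$ be the open ball of radius $r$ with the following centre: $x+(r-\rho(x))\nabla\rho(x)$ if $\rho(x)\le r$, and $x$ otherwise. This ball depends continuously on $x$ and is disjoint from $\overline\Omega$. It contains the open ball of radius $\min(\rho(x),r)$ about $x$. For $x\in M$ it is tangent to $M$ at $x$.

**Lemma 3.** *For every $\delta>0$ there is $\eta>0$ with the following property. Let $\alpha\in T^{c+\eta}\setminus U_\delta$. Let $S$ be a nonempty set of at most $K$ times $\tau$, each satisfying $\rho(\alpha(\tau))>\frac12\operatorname{depth}\alpha$. Then there is $\beta\in\mathcal L$ with*

$$\ell(\beta)<c-\eta,\qquad \beta(\tau)\in D(\alpha(\tau))\quad\text{for all }\tau\in S. \tag{4}$$

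*Proof.* Suppose that $(\alpha_q,S_q)$ are counterexamples with $\eta_q\to0$. Since $\beta=\alpha_q$ fails (4), we have $\ell(\alpha_q)\to c$.

We also have $\operatorname{depth}\alpha_q\to0$. Otherwise, along a subsequence, shrinking $\alpha_q$ towards $\alpha_q(0)$ by a fixed ratio close to $1$ would give (4).

After passing to a subsequence, the points $\alpha_q(\tau)$, $\tau\in S_q$, therefore converge in cyclic order to points $x_1,\dots,x_m\in M$. Clearly $L(x)\le c$. For any $y_i\in D(x_i)$, the polygon through the $y_i$ at the times $S_q$ satisfies the second condition in (4) for large $q$. Hence $L(y)\ge c$. It follows that $L(x)=c$ and that $x$ minimizes $L$ on $\prod\overline{D(x_i)}$.

Since $\ell(\alpha_q)\to L(x)$, each arc of $\alpha_q$ between consecutive marked times exceeds its chord in length by $o(1)$. So $\alpha_q$ converges uniformly, up to reparametrization, to the polygon $x$. This polygon lies in $\overline\Omega$, because the depths tend to zero.

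Merge consecutive equal vertices of $x$. A merged vertex can be moved into its ball in any direction $v$ with $\langle v,\nu\rangle>0$. Minimality gives $\langle u_{\rm in}-u_{\rm out},v\rangle\ge0$ for all such $v$, so $u_{\rm in}-u_{\rm out}=\lambda\nu$ with $\lambda\ge0$. Deleting the vertices with $\lambda=0$ leaves an orbit in $\mathcal P$. Thus $\alpha_q\in U_\delta$ for large $q$, a contradiction. ∎

**Lemma 4.** *Let $\delta>0$ and $j\le K-2$. Write $H_j^\delta=H_j(U_\delta\cap T^b,U_\delta\cap T^a)$. For $a<c<b$ sufficiently close to $c$:*

1. *The map $H_j^{3\delta}\to H_j(T^b,T^a)$ is onto.*
2. *A class in $H_j^{\delta}$ that vanishes in $H_j(T^b,T^a)$ already vanishes in $H_j^{3\delta}$.*

*Proof.* Take $\eta$ from Lemma 3 and put $\theta=\min(1,\delta/\operatorname{diam}B)$. Assume that $a$ and $b$ are at distance less than $\theta\eta/2$ from $c$. Let $f:Z\to T^b$ be a continuous map from a finite polyhedron of dimension less than $K$.

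The condition $\rho(f(z)(\tau))>\frac12\operatorname{depth}f(z)$ is open in $z$. So we can cover $Z$ by finitely many closed sets $F_v$, with no point in more than $K$ of them, and choose times $\tau_v$ satisfying this condition on $F_v$. Put $S(z)=\{\tau_v:z\in F_v\}$. Then $S(z')\subset S(z)$ for $z'$ near $z$.

For $z$ in the compact set $Z'=Z\setminus f^{-1}(U_\delta)$, Lemma 3 gives a loop satisfying (4) for $(f(z),S(z))$. The same loop works for nearby points. The conditions (4) are convex in $\beta$, so a partition of unity gives a continuous family $\beta(z)$, $z\in Z'$, satisfying them.

Choose a continuous $\chi:Z\to[0,1]$ that vanishes near the closure of $f^{-1}(U_\delta)$ and equals $1$ outside $f^{-1}(U_{2\delta})$. Set

$$f_s=f+s\theta\chi\,(\beta-f),\qquad 0\le s\le1 .$$

For $\tau\in S(z)$ the point $f_s(z)(\tau)$ lies in $D(f(z)(\tau))$, so $f_s(z)\in T$. By convexity, $\ell(f_s)\le\max(\ell(f),c-\eta)$. The homotopy therefore preserves membership in $T^a$ and in $T^b$. It is stationary on $f^{-1}(U_\delta)$.

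Where $\chi=1$ we have $\ell(f_1)\le b-\theta\eta<a$. Elsewhere $f\in U_{2\delta}$, and hence $f_1\in U_{3\delta}$. Thus $f_1(Z)\subset (U_{3\delta}\cap T^b)\cup T^a$.

Apply this deformation to a relative $j$-cycle for (1), and to a bounding $(j+1)$-chain for (2). Excision finishes the proof. ∎

## 4. The contribution of an orbit

Let $P=\gamma^k$ be an ordinary nondegenerate orbit of length $c$, where $\gamma$ is non-iterated and has $n$ reflections. Put $m=kn$. The group $\mathbb Z/k$ acts on configurations $x\in(\mathbb R^d)^m$ near $p=(p_i)$ by shifting indices by $n$.

### A finite-dimensional model

Describe $x_i$ by its projection to $M$ and its height $h_i=\rho(x_i)$. By (1), $\partial L/\partial h_i=\lambda_i>0$ at $p$. The equivariant Morse lemma with parameters $h$ gives

$$L=|\xi_+|^2-|\xi_-|^2+\psi(h),\qquad \psi(0)=c,\quad \partial_i\psi(0)=\lambda_i .$$

Here $\xi_\pm$ lie in the positive and negative spaces $E_\pm$ of the Hessian. Put $y_i=h_i\int_0^1\partial_i\psi(th)\,dt$. Then $(\xi_+,\xi_-,y)$ are equivariant local coordinates, $y_i$ has the sign of $h_i$, and $\psi=c+\sum y_i$.

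With $y_*=\max y_i$ we can write

$$L=c+\underbrace{|\xi_+|^2+m\,y_*}_{A_+}-\underbrace{\Bigl(|\xi_-|^2+\sum_i(y_*-y_i)\Bigr)}_{A_-}.$$

The function $A_-$ is defined on the vector space

$$E=E_-\oplus\bigl(\mathbb R^m/\mathbb R(1,\dots,1)\bigr),\qquad \dim E=\deg P-1,$$

and increases strictly along rays from $0$.

A *box* is a set $V=\{|\xi_+|^2+m|y_*|<e,\ A_-<e\}$ with $e>0$ small. Boxes form a basis of invariant neighbourhoods of $p$. Put

$$V^t=V\cap\{\max h_i>0\}\cap\{L<t\}.$$

The projection $V^t\to E$ has convex fibres and image $\{c-t<A_-<e\}$. It has a continuous section over this image, given by $\xi_+=0$ and small $y_*>0$. So for $c-e<a<c<b$ it induces an isomorphism

$$H_*(V^b,V^a)\cong H_*(E,E\setminus0). \tag{5}$$

The shift by $n$ has determinant $(-1)^{(k-1)n}$ on the second summand of $E$, and $(-1)^{(k-1)\Lambda(-1)}$ on $E_-$. By (3), it acts on (5) as $+1$ if $P$ is good and as $-1$ otherwise.

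Let $\Theta$ be the convex set of strictly increasing real sequences $(t_i)_{i\in\mathbb Z}$ with $t_{i+m}=t_i+1$. The shift by $n$ generates a free and proper action of $\mathbb Z$ on $\Theta$. Define

$$Q(V)=(V\times\Theta)/\mathbb Z,\qquad Q(V)^t=(V^t\times\Theta)/\mathbb Z .$$

These spaces fibre over $\Theta/\mathbb Z\simeq S^1$. From (5) and the Wang sequence we obtain:

**Lemma 5.** *For $a<c<b$ close to $c$, the space $H_*(Q(V)^b,Q(V)^a)$ is zero if $\mathbb F=\mathbb Q$ and $P$ is not good. Otherwise it is $\mathbb F$ in degrees $\deg P-1$ and $\deg P$, and zero in all other degrees. An inclusion of boxes induces an isomorphism.*

Let $\iota:Q(V)\to\mathcal L$ send $[x,t]$ to the piecewise affine loop that is at $x_i$ at time $t_i$. It maps $Q(V)^t$ into $T^t$.

### Straightening loops

The next lemma is a version of Birkhoff's curve shortening that keeps a loop from retreating into the table.

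**Lemma 6.** *Let $V$ be a small box. For sufficiently small $\delta$ there are a continuous map $\Phi:U_{3\delta}(P)\to Q(V)$ and a box $V'\subset V$ with $\iota(Q(V'))\subset U_\delta(P)$, such that the following hold for all $t$, with homotopies independent of $t$.*

1. *$\Phi$ maps $U_{3\delta}(P)\cap T^t$ into $Q(V)^t$, and $\iota\Phi$ is homotopic to the inclusion $U_{3\delta}(P)\cap T^t\to T^t$.*
2. *$\Phi\iota$ is homotopic to the inclusion $Q(V')^t\to Q(V)^t$.*

*Proof.* **Step 1: one reflection.** Let $g_i$ be the midpoint of the edge $p_{i-1}p_i$, and let $N_i$ be a small closed ball about $p_i$. Consider triples $(g,g',h)$ near $(g_i,p_i,0)$ with $\rho(g')\le h$. We claim that

$$x\mapsto|g-x|+|x-g'|$$

has a unique minimum point $X_i(g,g',h)$ on $N_i\cap\{\rho=h\}$. We also claim that $X_i$ is continuous, and that $X_i=g'$ when $\rho(g')=h$.

For $(g_i,p_i,0)$ the only minimum point is $p_i$. So for nearby data every minimum point $x$ is near $p_i$. Let $u(g,x)$ be the mirror image of $(x-g)/|x-g|$ in the tangent plane to the level set of $\rho$ at $x$.

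If $x\ne g'$, the direction from $x$ to $g'$ is either $u(g,x)$ or $(x-g)/|x-g|$. The latter would give $\rho(g')>h$. Thus in all cases $g'=x+s\,u(g,x)$ with $s\ge0$ small. The map

$$(x,s)\mapsto\bigl(x+s\,u(g,x),\ \rho(x)\bigr)$$

has invertible differential at $(p_i,0)$, because $u$ is transversal to $M$. The inverse function theorem, with parameter $g$, proves the claims.

**Step 2: a continuous phase.** Let $\varphi,\varphi'$ be two phases witnessing $\alpha\in U_{3\delta}(P)$. Then $\varphi-\varphi'$ is within $o(1)$ of a constant multiple of $\ell(\gamma)$, uniformly as $\delta\to0$. Indeed, any limit of the monotone curves $\{(\varphi(t),\varphi'(t))\}$, taken modulo translations by $c\mathbb Z^2$, is a monotone curve on which $P(s)=P(s')$. Since $P$ has unit speed, $s-s'$ is constant on it, and this constant is a period of $P$. The same argument shows that distinct orbits have disjoint neighbourhoods $U_{3\delta}(P)$ for small $\delta$.

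A phase that works for $\alpha$ also works for nearby loops, and convex combinations of phases are phases. A partition of unity therefore gives a phase $\varphi_\alpha$, defined modulo $\ell(\gamma)\mathbb Z$ and continuous in $\alpha$. Modulo $\ell(\gamma)\mathbb Z$, it is $o(1)$-close to every witnessing phase. In particular, $\sup|\alpha-P\circ\varphi_\alpha|=o(1)$.

**Step 3: the map $\Phi$.** Write $p_i=P(s_i)$. Choose $\kappa>0$ small, and then $\delta$ much smaller. Put

$$e_i=\varphi_\alpha^{-1}\Bigl(\frac{s_{i-1}+s_i}2\Bigr),\qquad t_i=\varphi_\alpha^{-1}(s_i-\kappa),\qquad t_i'=\varphi_\alpha^{-1}(s_i+\kappa).$$

Since $P$ is ordinary, $\alpha$ lies in $\Omega$ outside the intervals $[t_i,t_i']$. For $\tau\in[t_i,t_i']$ define

$$h_i(\tau)=\max_{[t_i,\tau]}\rho\circ\alpha,\qquad x_i(\tau)=X_i\bigl(\alpha(e_i),\alpha(\tau),h_i(\tau)\bigr).$$

For small $\kappa$ and $\delta$, every configuration made of such points lies in $V$. Set

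$$\Phi(\alpha)=\bigl[(x_i(t_i')),(t_i)\bigr].$$

Adding $\ell(\gamma)$ to the phase shifts the indices by $n$, so $\Phi$ is well defined.

**Step 4: proof of (1).** Deform $\alpha$ in three stages, for all $i$ simultaneously.

- Deform $\alpha|_{[e_i,t_i]}$ linearly to the affine segment with the same endpoints.
- As $\tau$ runs from $t_i$ to $t_i'$, replace the part on $[e_i,\tau]$ by the two segments $\alpha(e_i)\to x_i(\tau)\to\alpha(\tau)$, with the corner at time $t_i$. This is continuous in $W^{1,1}$ at $\tau=t_i$, because $x_i(t_i)=\alpha(t_i)$.
- Deform the part between consecutive corners $x_i(t_i')$ linearly to the affine segment.

The result is $\iota\Phi(\alpha)$. The first and third stages do not increase length, by convexity. In the second stage, $\alpha|_{[t_i,\tau]}$ meets $N_i\cap\{\rho=h_i(\tau)\}$, so the two segments are no longer than $\alpha|_{[e_i,\tau]}$. Thus the length never exceeds $\ell(\alpha)$.

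At every moment the loop contains a point of height $h_i(t_i')$, for each $i$. If $\alpha\in T$, one of these heights is positive, so the deformation stays in $T$. This proves (1).

**Step 5: proof of (2).** Let $V'$ be so small that $\iota(Q(V'))\subset U_\delta(P)$, and let $\alpha=\iota[x,(\tau_i)]$ with $x\in V'$. With matching labels, $t_i<\tau_i<t_i'$.

By transversality, for small $V'$ the function $\rho\circ\alpha$ increases on $[t_i,\tau_i]$ and decreases on $[\tau_i,t_i']$. Hence $x_i(\tau_i)=x_i$, and $h_i(\tau)=\rho(x_i)$ for $\tau\ge\tau_i$.

Let $\tau$ run from $\tau_i$ to $t_i'$, for all $i$ at once. The configuration $(x_i(\tau))$ keeps its heights. Its perimeter is at most $L(x)$, by the estimate in Step 4. Interpolating the times linearly in $\Theta$ completes the homotopy. ∎

**Proof of Theorem C.** Take $K=j+2$. Orbits with more than $K$ reflections have no generators of degree $j$, and $\mathcal P$ is finite by Lemma 1. For each $P\in\mathcal P$ choose $V_P'\subset V_P$ as in Lemma 6, with a common $\delta$ for which the sets $U_{3\delta}(P)$ are disjoint. We claim that, for $a<c<b$ close to $c$,

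$$\iota_*:\bigoplus_{P\in\mathcal P}H_j\bigl(Q(V_P')^b,Q(V_P')^a\bigr)\longrightarrow H_j(T^b,T^a) \tag{6}$$

is an isomorphism.

By Lemmas 4(1) and 6(1), every class comes from the spaces $Q(V_P)$. By Lemma 5 it then comes from the spaces $Q(V_P')$. So (6) is onto.

A class in the kernel vanishes in $H_j^{3\delta}$ by Lemma 4(2). Applying $\Phi$ and Lemma 6(2), we see that it vanishes in the homology of the pairs $(Q(V_P)^b,Q(V_P)^a)$. By Lemma 5 it is zero.

Lemma 5 now gives the dimension. ∎

## 5. Proof of Theorem B

**Lemma 7.** *In a bumpy table there is a family of disjoint pairs of generators with the following properties. Every generator of level greater than $2R$ belongs to a pair. In each pair $(x,y)$,*

$$\operatorname{degree}(y)=\operatorname{degree}(x)+1,\qquad 0<\operatorname{level}(y)-\operatorname{level}(x)\le R .$$

*Proof.* Put $W_j(t)=\widetilde H_j(T^t)$. By Lemma 1 there are finitely many generators of each degree.

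Suppose that $c$ is not the level of a generator of degree $j$ or $j+1$. By Theorem C, $W_j(a)\to W_j(b)$ is an isomorphism for all $a<c<b$ near $c$. Also $T^c=\bigcup_{a<c}T^a$. So $W_j$ changes at only finitely many levels, each time by a map with finite-dimensional kernel and cokernel.

The map $W_j(t-R)\to W_j(t)$ is zero by Lemma 2(a). Hence $W_j(t)$ is finite-dimensional for $t>R$. On this range $W_j$ is therefore a finite direct sum of interval modules, called *bars*. Each bar has length at most $R$.

For $c>R$, the exact sequence of the pair $(T^b,T^a)$ and Theorem C give

$$\#\{\text{generators of degree }j\text{ and level }c\}=\#\{\text{bars of }W_j\text{ starting at }c\}+\#\{\text{bars of }W_{j-1}\text{ ending at }c\}.$$

Assign the generators bijectively to these endpoints, and pair the two ends of each bar that starts above $R$. ∎

Suppose that generators of two orbits $P$ and $P'$ are paired. Then $|\deg P-\deg P'|\le2$ and $|\ell(P)-\ell(P')|\le R$. By (2),

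$$|\sigma(P')-\sigma(P)|\;\ell(P')\le 2d+R\,\sigma(P). \tag{7}$$

### Part 1

Take $\mathbb F=\mathbb F_2$. Suppose that all periodic trajectories are necks. By Lemma 1 there are finitely many, say $\gamma_1,\dots,\gamma_N$ with $N\ge0$.

Each $\gamma_s$ runs along a chord normal to $M$ at both ends. Extend this chord slightly beyond both ends to an open segment $J_s\subset B$. Regard the chord as a one-dimensional table with ambient set $J_s$, and let $T_s\subset T$ be its space of loops. Lemma 2(a) and the proof of Theorem C apply unchanged in dimension one. The orbits of this table are the iterates $\gamma_s^k$.

Consider the local model of $\gamma_s^k$ in $\Omega$. Here $E_-=0$, so on $V^a$ the coordinates $y_i$ take both signs. Since $y_i$ and $h_i$ have the same sign, the projection in (5) is linearly homotopic, as a map of pairs, to

$$x\mapsto(h_i)\bmod\mathbb R(1,\dots,1).$$

The same holds for the one-dimensional table, and the heights agree. So the inclusion of local models is an isomorphism on homology.

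By (6), the map

$$\bigoplus_s H_*(T_s^b,T_s^a)\to H_*(T^b,T^a)$$

is an isomorphism whenever $[a,b]$ contains at most one length of an orbit, and that length is interior to the interval. These lengths form a discrete set. By the five lemma, the map is an isomorphism for small $a>0$ and arbitrarily large $b$.

Let $b\to\infty$. The spaces $T$ and $T_s$ are acyclic by Lemma 2(a), so

$$\bigoplus_s H_{d-1}(T_s^a)\cong H_{d-1}(T^a).$$

The right side is nonzero by Lemma 2(b). But for small $a$, the space $T_s^a$ has two components, one at each end of the chord. Each is contractible: shrink a loop to its deepest point, and note that these points fill an interval. Since $d\ge2$, the left side is zero. This is a contradiction. ∎

### Part 2

Take $\mathbb F=\mathbb Q$. Since $\gamma$ is not a neck, $\mu=\mu(\gamma)>2$. Let

$$G=\{\deg\gamma^k:\ \gamma^k\text{ good}\}.$$

All elements of $G$ have the same parity. Odd iterates are good, so by (2) the set $G$ is infinite and has bounded gaps. Also by (2), an interval of length $N$ contains at most $N/\mu+O(1)$ elements of $G$. As $\mu>2$, every sufficiently long interval contains an integer of the right parity that is not in $G$. Therefore

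$$G'=\{m\in G:\ m-2\notin G\}$$

is infinite and has bounded gaps.

For large $m\in G'$, let $k$ be the largest integer with $\deg\gamma^k=m$. The generator $(\gamma^k)^-$ has degree $m-1$. Its partner has either degree $m$ and higher level, or degree $m-2$ and lower level.

This partner cannot come from an iterate of $\gamma$ or of its reverse. By parity, it would be the plus-generator of an iterate of degree $m$ or $m-2$. The first case contradicts the maximality of $k$, and the second contradicts $m-2\notin G$.

Let $Y$ be the set of these partners. Since $G'$ has bounded gaps, there is $c_0>0$ such that, for large $t$, at least $c_0t$ elements of $Y$ have level at most $t$.

Let $\Gamma$ be the set of periodic trajectories $\gamma'\ne\gamma$ with $|\sigma(\gamma')-\sigma(\gamma)|<\varepsilon$. By (7):

- all but finitely many elements of $Y$ come from trajectories in $\Gamma$;
- each $\gamma'\in\Gamma$ contributes only finitely many elements, because $\sigma(\gamma')\neq\sigma(\gamma)$.

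Counting both orientations, $\gamma'$ has at most $4t/\ell(\gamma')$ generators of level at most $t$. Suppose that $\sum_\Gamma1/\ell(\gamma')$ converges. Remove finitely many terms so that the remaining sum is below $c_0/8$. Then $c_0t\le c_0t/2+O(1)$, which is false for large $t$.

So $\sum_\Gamma 1/\ell(\gamma')=\infty$. Finally,

$$n(\gamma')\le\mu(\gamma')\le(\sigma(\gamma)+\varepsilon)\,\ell(\gamma')\qquad(\gamma'\in\Gamma),$$

and hence $\sum_\Gamma1/n(\gamma')=\infty$. ∎

### Part 3

Take $\mathbb F=\mathbb F_2$. Suppose that there are finitely many periodic trajectories, all hyperbolic. By Part 1 one of them is not a neck; let $\sigma_0$ be its slope. Let $N$ be the number of non-iterated orbits of slope $\sigma_0$, and let $N_0<N$ be the number of necks among them.

Let $D$ be a large common multiple of their integers $\mu$. An orbit of slope $\sigma_0$ and degree $D'$ has length $D'/\sigma_0$. So the orbits of slope $\sigma_0$ have $2N$ generators at level $D/\sigma_0$, of degrees $D-1$ and $D$.

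There are finitely many slopes, so by (7) the partners of these generators also have slope $\sigma_0$. They lie at other levels and have degrees between $D-2$ and $D+1$. Thus they come from orbits of degree $D'$ with $0<|D'-D|\le2$.

The integer $\mu\ge2$ of the underlying trajectory divides $D'-D$. So this trajectory is a neck, and $D'=D\pm2$. Each of these $2N_0$ orbits has only one generator in the required range of degrees. Hence $2N\le2N_0$, a contradiction. ∎

## 6. Proof of Theorem A

We use the following generic properties of periodic reflecting rays, proved by Petkov and Stoyanov; see [PS, Chapter 6] and [S].

**Theorem (Petkov–Stoyanov).** *There is a residual set $\mathcal E_0\subset\mathcal E$ such that, for every $f\in\mathcal E_0$:*

- *every periodic trajectory of $\Omega_f$ is ordinary;*
- *no eigenvalue of its linearized Poincaré map is a root of unity;*
- *two distinct periodic trajectories have no common reflection point;*
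- *the ratio of the lengths of two distinct periodic trajectories is irrational.*

The first two properties say that $\Omega_f$ is bumpy. By Theorem B it remains to show that, generically, distinct periodic trajectories have distinct slopes.

Let $\mathcal Z$ be the space of triples $(f,P,P')$, where $P$ and $P'$ are labelled ordinary nondegenerate orbits of $\Omega_f$ with no common vertex. This space is second countable. By the implicit function theorem, the projection $\mathcal Z\to\mathcal E$ is a local homeomorphism. Let $\mathcal Z_0$ be the closed subset on which $P$ is not hyperbolic and $\sigma(P)=\sigma(P')$.

We claim that $\mathcal Z_0$ has empty interior. Take $(f,P,P')\in\mathcal Z_0$. The vertices of $P$ do not lie on $P'$. Perturb the wall in small neighbourhoods of these vertices, keeping the vertices and their tangent planes fixed and adding a small constant $\kappa$ to all principal curvatures there.

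Both polygons remain orbits with the same lengths, and $\sigma(P')$ does not change. The forms $H_z$ of $P$ become

$$H_z^\kappa(v)=H_z(v)-\kappa\sum_j\lambda_j|v_j|^2 .$$

Let $\kappa>0$. The index of $H_z^{\kappa}$ is at least that of $H_z^{-\kappa}$ for every $z$. Since $P$ is not hyperbolic, some $H_{z_0}$ has a kernel, and the inequality is strict on an arc around $z_0$. By (2), the perturbations $\kappa$ and $-\kappa$ give different values of $\sigma(P)$. At least one of these differs from $\sigma(P')$. This proves the claim.

Cover $\mathcal Z$ by countably many open sets that project homeomorphically onto open subsets of $\mathcal E$. The claim shows that the projection of $\mathcal Z_0$ is meagre.

Let $f\in\mathcal E_0$ lie outside this projection, and let $\gamma\ne\gamma'$ be periodic trajectories of $\Omega_f$. If one of them is not hyperbolic, their slopes differ by the choice of $f$. If both are hyperbolic, then $\mu(\gamma)$ and $\mu(\gamma')$ are positive integers while $\ell(\gamma)/\ell(\gamma')$ is irrational, so the slopes again differ.

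Parts 1 and 2 of Theorem B now give $\sum_\gamma 1/n(\gamma)=\infty$. ∎
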